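\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}[1]{\C\mathrm{P}^{#1}}
\newcommand{\tCP}{\widetilde{\C\mathrm{P}}{}^{n}}
\newcommand{\tP}{\widetilde{P}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\moduli}{\mathcal{M}}
\newcommand{\curve}{\mathcal{C}}
\newcommand{\St}{\mathcal{P}^1}

\title[Exotic automorphisms of $\CP{m} \times \CP{n}$]{Exotic symplectic automorphisms\\ of $\CP{m} \times \CP{n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
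\maketitle

\section{Introduction}

Write $P_{mn}$ for $\CP{m} \times \CP{n}$, and $\eta_{mn}$ for the sum of the Fubini--Study forms, scaled so that a line in either factor has area one. The inclusion of the symplectic automorphism group into the diffeomorphism group gives maps
\[
\beta_i: \pi_i(\Aut(P_{mn},\eta_{mn})) \longrightarrow \pi_i(\Diff(P_{mn})).
\]
Seidel \cite{seidel} showed that $\beta_i$ fails to be onto for odd $i \leq \max\{2m-1,2n-1\}$. Our result concerns the kernel, for $i = 0$.

\begin{theorem} \label{th:main}
Let $p$ be an odd prime, $n = p^2-p-1$ and $m = n-3$. Then $\Aut(P_{mn},\eta_{mn})$ is disconnected. In fact, the kernel of $\beta_0$ contains an element of order $p$.
\end{theorem}

The case $p = 3$ gives an automorphism of $\CP{2} \times \CP{5}$ which is isotopic to the identity smoothly but not symplectically. For comparison, Gromov \cite{gromov85} proved that the automorphism groups of $P_{11}$ and of $\CP{2}$ retract onto their groups of K\"ahler isometries. For $m \neq n$ the K\"ahler isometries of $P_{mn}$ form the connected group $PU(m+1) \times PU(n+1)$. Hence the extension of Gromov's theorem to arbitrary $m$ and $n$ is false already on the level of path components.

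The best known automorphisms which are smoothly but not symplectically trivial are squared Dehn twists along Lagrangian two-spheres \cite{seidel-lectures}. For homogeneous manifolds of higher dimension, the published results mostly detect families which come from Lie groups, as in \cite{kedra-mcduff,savelyev-shelukhin}, or obstruct smooth families from being symplectic, as in \cite{seidel}. To our knowledge, no automorphism of any $(P_{mn},\eta_{mn})$ was known which is not symplectically isotopic to an isometry.

The closest earlier work is that of Dimitroglou Rizell and Evans \cite{dre}. They used cotangent lifts of exotic families of diffeomorphisms to obtain nontrivial families of automorphisms of $T^*S^d$ and of Milnor fibres. Their proof rests on the method of Abouzaid \cite{abouzaid} and Ekholm--Smith \cite{ekholm-smith}, in which a framed moduli space of holomorphic discs detects an exotic sphere. We use both ideas. We also use the device of trading two parameters of a family for an extra complex dimension, which is the symplectic Gromoll map of Casals, Keating and Smith \cite{cks}. The argument of \cite{dre} takes place in exact manifolds and needs a Lagrangian submanifold which meets a given Lagrangian sphere once. Our automorphism is supported near a null-homologous isotropic sphere in a closed manifold, and has to be detected in another way.

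We detect it by means of the curves studied in \cite{seidel}, the pseudo-holomorphic spheres in the class of a line in $\CP{n}$. Those which meet a fixed copy of $\CP{m}$ sweep out a blowup of $P_{mn}$ with degree one. In place of a homology class, we extract from this map its normal invariant in the sense of surgery theory. The invariant turns out to be determined by twice an exotic $2n$-sphere. Seidel's splitting theorem enters in the proof that it obstructs symplectic isotopies.

Section \ref{sec:normal} collects the topology that we need, and section \ref{sec:construction} constructs the automorphisms. Holomorphic curves first appear in section \ref{sec:invariant}, where the invariant is defined. Its vanishing property is proved in section \ref{sec:vanishing}, and its value is found in section \ref{sec:computation}. The last section completes the proof of Theorem \ref{th:main}. It also contains a short counterexample to the conjecture which concludes \cite{seidel}.

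\section{Normal invariants \label{sec:normal}}

Let $X$ be a compact oriented manifold, possibly with corners. By a \emph{normal map} to $X$ we mean a map $e: C \to X$ of degree one which restricts to a diffeomorphism of the boundaries, together with a stable isomorphism $TC \cong e^*TX$. Over the boundary, this isomorphism is not required to be the derivative of $e$. A normal map has a normal invariant $\nu(e) \in [X/\partial X, G/O]$, with the following standard properties \cite{wall,madsen-milgram}.
\begin{enumerate}
\item[(N1)] $\nu(e)$ is unchanged by a normal cobordism which is a diffeomorphism over $\partial X \times [0,1]$. If $e$ is a homotopy equivalence, $\nu(e)$ is independent of the bundle isomorphism. It vanishes for diffeomorphisms.
\item[(N2)] If $e$ is a diffeomorphism over the complement of a compact subset of an open set $W \subset X$, then $\nu(e)$ is the extension by zero of a compactly supported class on $W$, which depends only on the part of $e$ over $W$. We use this to allow noncompact targets.
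\item[(N3)] The restriction of $\nu(e)$ to a submanifold is the normal invariant of its transverse preimage.
\item[(N4)] Let $d = \dim X$. Suppose that $e: X \to X$ is supported in a half-ball at the boundary. The diffeomorphism $e|\partial X$ defines an element of the group $\Theta_d$ of homotopy spheres. Up to a universal sign, $\nu(e)$ is the image of this element in $\pi_d(G/O)$, composed with the collapse $X/\partial X \to S^d$.
\end{enumerate}

From now on $p,m,n$ are as in Theorem \ref{th:main}, $(P,\eta) = (P_{mn},\eta_{mn})$, and
\[
k = 2m+2 = 2n-4.
\]
Note that $m \geq p-1$ and that $p$ divides $n+1$. Choose a hyperplane $H \subset \CP{n}$ and affine coordinates $(z',z) \in \C^{n-1} \times \C$ on its complement. Let $o \in H$ be the point at infinity of the $z$-axis, and $F = \CP{m} \times \{o\}$. The blowup $\tCP$ at $o$ is the space of pairs consisting of a line through $o$ and a point on that line. Put $\tP = \CP{m} \times \tCP$. The lines not contained in $H$ form an open subset
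\[
N \times S^2 \subset \tP, \qquad N = \CP{m} \times \C^{n-1}, \quad S^2 = \C \cup \{\infty\}.
\]
We also fix a product $B = B' \times D \subset \C^{n-1} \times \C$ of small open balls around the origin.

A \emph{Hopf sphere} is an embedded $S^{2m+1} \subset \CP{m} \times B$ whose projection to $\CP{m}$ is homotopic to the Hopf map. A framing of its normal bundle defines a Pontryagin--Thom map $c: \tP_+ \to S^{2n-1}$.

\begin{lemma} \label{th:hopf}
Let $c$ be the Pontryagin--Thom map of a framed Hopf sphere. If the order of $\theta \in \pi_{2n}(G/O)$ is divisible by $p$, then $\theta \circ \Sigma c \in [\Sigma \tP_+,G/O]$ is nonzero.
\end{lemma}

\proof By Sullivan's splitting \cite[Chapter 5]{madsen-milgram}, the $p$-localization of $G/O$ is the product of that of $BSO$ and a space whose homotopy groups are the $p$-primary cokernel of $J$. Since $n$ is odd, the $p$-primary part of $\theta$ lies in the second factor. By \cite{toda} the first two nonzero homotopy groups of that factor have order $p$ and lie in dimensions $2p(p-1)-2 = 2n$ and $2n+2p-3$. They are related by composition with the element $\alpha_1$, which is detected by the Steenrod power $\St$. The first $k$-invariant is therefore $\St$. Hence it suffices to show that the functional operation
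\[
\St_c[S^{2n-1}] \in H^{2n+2p-4}(\tP;\Z/p) \big/ \St H^{2n-2}(\tP;\Z/p)
\]
is nonzero.

The map $c$ factors through a map $c': \CP{m}_+ \wedge S^{2n} \to S^{2n-1}$. All Hopf spheres are isotopic, by general position. We may therefore assume that ours is a circle bundle in the tautological line bundle $\xi \subset \CP{m} \times \C^{m+1} \subset \CP{m} \times \C^n$. Push the interior of the disc bundle into $\CP{m} \times \C^n \times (0,\infty)$. Its normal bundle is stably $-\xi$. Being framed along the boundary, the normal bundle descends to the quotient of the disc bundle by the circle bundle, which is $\CP{m+1}$. The Pontryagin--Thom construction gives a homology equivalence from the mapping cone of $c'$ to the resulting Thom space over $\CP{m+1}$.

Let $u$ be the hyperplane class. Because $m \geq p-1$, restriction to $\CP{m}$ shows that $\St$ multiplies the Thom class by $-u^{p-1}$. Thus the functional operation is represented by $\pm u^{p-2} \times [\mathrm{point}]$.

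This class restricts to a generator of the top cohomology of $Z = \CP{p-2} \times \tCP$. Up to sign, the operation $\St$ into the top degree of $Z$ is multiplication by the sum of the $(p-1)$-st powers of the Chern roots of $Z$. If $h$ and $\epsilon$ denote the hyperplane class and the exceptional class, so that $h\epsilon = 0$, that sum is
\[
n(h-\epsilon)^{p-1} + h^{p-1} + \epsilon^{p-1} = (n+1)(h^{p-1}+\epsilon^{p-1}) \equiv 0 \pmod p.
\]
So our class is not in the image of $\St$. \qed

Let $\Diff_c(\R^k)$ be the group of compactly supported diffeomorphisms. An element $f \in \pi_3(\Diff_c(\R^k))$ can be regarded as a diffeomorphism of $\R^{k+3}$, and so defines an element of $\Theta_{k+4} = \Theta_{2n}$. Denote its image in $\pi_{2n}(G/O)$ by $\theta_f$. This is additive in $f$.

\begin{lemma} \label{th:gromoll}
There is an $f \in \pi_3(\Diff_c(\R^k))$, of order a power of $p$, such that $\theta_f$ has order $p$.
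\end{lemma}

\proof The map $\Theta_{2n} \to \pi_{2n}(G/O)$ is an isomorphism on the $p$-primary parts, which have order $p$. It is enough to lift a generator to an element of finite order, since one can then pass to its $p$-primary component.

For $p = 3$, Frank \cite{frank} showed that the image of the plumbing pairing $\pi_3(SO(6)) \otimes \pi_6(SO(3)) \to \Theta_{10}$ contains the elements of order three. The map $\pi_3(SO(4)) \to \pi_3(SO(6))$ is onto. On the finite group $\pi_3(SO(4)) \otimes \pi_6(SO(3))$ the pairing factors through $\pi_3(\Diff_c(\R^6))$, by \cite{abk}; see also \cite[Section 2]{css}.

For $p \geq 5$ we have $k \geq 34$. The cokernel of $\pi_{i+1}(\Diff_c(\R^d)) \to \pi_i(\Diff_c(\R^{d+1}))$ injects into $\pi_i$ of the concordance space of the $d$-disc. For $i = 0,1,2$ and $d \geq 34$ these groups are in the stable range \cite{igusa}, and equal $0$, $\Z/2$ and $0$ \cite{rognes}. So a lift exists. It has finite order because $\pi_3(\Diff_c(\R^k)) \otimes \Q = 0$ for even $k$ in this range \cite{farrell-hsiang}. \qed

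\section{Automorphisms from exotic spheres \label{sec:construction}}

After shrinking $B$, we can replace the Fubini--Study form on $\CP{n}$ by a cohomologous K\"ahler form which is the standard flat form on $B$. By Moser's theorem this does not change the symplectic manifold, and we keep the notation $\eta$. Let $\Gamma \subset \Aut(P,\eta)$ be the subgroup of maps with compact support in $\CP{m} \times B$.

Identify $T^*\R^k$ with $\C^k$, with coordinates $w = x+iy$ and the standard form $\omega$. Let $K = \{y = 0\}$ be the zero section, $U = \C^k \setminus K$, and $S = \{x = 0,\, |y| = 1\} \subset U$. The manifold $N$ also has complex dimension $k$. If $L$ is the hyperplane bundle of $\CP{m}$, the Euler sequence gives
\begin{equation} \label{eq:euler}
T\CP{m} \oplus \C \cong L^{\oplus (m+1)}.
\end{equation}
Over a simply connected subset of $N$ on which $L$ is trivial, this determines a stable complex trivialization of $TN$, unique up to homotopy. We call it the Euler trivialization.

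\begin{lemma} \label{th:embedding}
There is a symplectic embedding $\iota: U_0 \to \CP{m} \times B'$ of a tubular neighbourhood $U_0$ of $\{x = 0\}$ in $U$, such that $\iota(S) \times \{0\}$ is a Hopf sphere and $D\iota$ is stably homotopic to the Euler trivialization.
\end{lemma}

\proof Take a smooth embedding $S \to \CP{m} \times B'$ in the class of the Hopf map. Since $\dim S = k-1$, the Euler trivialization along it comes from a trivialization of $TN$ itself. Composing this with $TS \subset S \times \C^k$ gives an isotropic monomorphism $TS \to TN$. It is homotopic through monomorphisms to the derivative of the embedding, because the manifold of $(k-1)$-frames in $\R^{2k}$ is $k$-connected.

Gromov's $h$-principle for subcritical isotropic embeddings \cite[Section 12.4]{em} now gives an isotopic embedding which is isotropic, and whose derivative is homotopic to our monomorphism through isotropic ones. The isotropic neighbourhood theorem extends it to a neighbourhood of $S$, with derivative in the required class. Finally, view $U$ as the cotangent bundle of $\{y \neq 0\}$, and precompose with the lift of a radial diffeomorphism from $\{y \neq 0\}$ onto a thin shell around $\{|y| = 1\}$. \qed

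Represent $f \in \pi_3(\Diff_c(\R^k))$ by a smooth family $f_{t,z}$, with $t \in [0,1]$ and $z \in \C$, which is the identity for $t$ near $0$ or $1$ and for large $|z|$. For each $z$ the cotangent lifts of the $f_{t,z}$ form a Hamiltonian loop. Cut off its Hamiltonian, which is linear in $y$, for large $|y|$. The result is a compactly supported Hamiltonian isotopy $\psi_{t,z}$ of $\C^k$ which agrees with the loop near $K$. In particular $\psi_{1,z}$ has compact support in $U$. Set
\[
\Psi_t(w,z) = (\psi_{t,z}(w),z), \qquad \Psi = \Psi_1 \in \Diff_c(U \times \C).
\]
Let $\omega_{\C}$ be the area form of the $z$-plane, and
\begin{equation} \label{eq:forms}
\Omega_t = (1-t)\omega + t\Psi_*\omega, \qquad \eta_t = \Omega_t + \omega_{\C}.
\end{equation}
The form $\Psi_*\omega - \omega$ has a primitive with compact support in $U \times \C$, and it vanishes on the fibres $\C^k \times \{z\}$. If we replace $z$ by $z/R$ in the family, with $R$ large, it becomes uniformly small. Then all the $\eta_t$ are symplectic. Moser's method gives an isotopy $\chi_t$, compactly supported in $U \times \C$, with $\chi_t^*\eta_t = \eta_0$. So $\chi_1^{-1}\Psi$ is symplectic.

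Now conjugate all these data by
\begin{equation} \label{eq:scaling}
(x,y,z) \longmapsto (\varepsilon^2 x,y,\varepsilon z),
\end{equation}
which multiplies $\omega$ and $\omega_{\C}$ by $\varepsilon^2$. We keep the same names for the conjugated objects. For small $\varepsilon$ the supports of $\Psi$ and $\chi_t$ lie in $U_0 \times D$, which we identify with a subset of $P$ by means of $\iota \times \id$. Extending by the identity, we obtain
\[
\Phi_f = \chi_1^{-1}\Psi \in \Gamma.
\]

\begin{prop} \label{th:smooth}
The assignment $f \mapsto \Phi_f$ is a homomorphism $\pi_3(\Diff_c(\R^k)) \to \pi_0(\Gamma)$. If the order of $f$ is a power of $p$, then $\Phi_f$ is smoothly isotopic to the identity.
\end{prop}

\proof The construction can be carried out in compact families, so the isotopy class of $\Phi_f$ depends only on the homotopy class of $f$. The sum of two classes is represented by placing representatives over disjoint discs in the $z$-plane. The resulting automorphism is then the product of the two individual ones.

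For the second statement it suffices to show that $\Psi$ is trivial in $\pi_0(\Diff_c(U \times \C))$, since \eqref{eq:scaling} moves any compactly supported isotopy into $U_0 \times D$. Restricting $\Psi_t$ to $K \times \C$ gives a loop in the space $\mathcal{E}$ of framed embeddings $\R^{k+2} \to \R^{2k+2}$ which are standard at infinity. This loop depends additively on $f$, and the connecting map of the isotopy extension fibration takes it to $[\Psi]$. So we need only see that $\pi_1(\mathcal{E})$ has no odd torsion.

Without the framings, the embedding space has fundamental group $\Z/2$ for $k = 6$ and is simply connected for $k > 6$ \cite[Proposition 3.9]{budney}. The framings contribute $\pi_{k+3}(SO(k))$. At odd primes and in dimensions less than $2k-1$, the space $SO/SO(k)$ has the homotopy groups of $S^k$. Since $\pi_{k+4}(S^k) = 0$ and $\pi_*(SO)$ has no odd torsion, neither does $\pi_{k+3}(SO(k))$. \qed

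\section{The lines which meet $F$ \label{sec:invariant}}

Let $A \in H_2(P;\Z)$ be the class of a line in $\CP{n}$, and $J_0$ the standard complex structure of $P$. The class $A$ has the least possible positive area. Hence, for almost complex structures tamed by forms in the class $[\eta]$, spheres in this class are simple and do not bubble. Generic compact families of such structures therefore have compact smooth moduli spaces, and the same holds when a constraint is imposed at a marked point \cite[Chapters 3 and 4]{mcduff-salamon}.

Take $\Phi \in \Gamma$, and write $\widetilde\Phi$ for its lift to $\tP$. The maps $P \to \CP{n}$ which take $\CP{m} \times B$ into $B$ and agree with $\pr_2$ elsewhere form a convex set. In particular there is a \emph{linear homotopy} between $\pr_2$ and $\pr_2\Phi$.

Choose a generic path $J_t$ of tame almost complex structures from $J_0$ to $\Phi_*J_0$. Let $\moduli$ be the space of pairs $(t,u)$, where $u = (u_1,u_2): S^2 \to \CP{m} \times \CP{n}$ is a $J_t$-holomorphic map of class $A$ with $u(\infty) \in F$, taken modulo reparametrizations fixing $\infty$. It has dimension $2m+2n-1$. Let $\curve \to \moduli$ be the universal curve. Over $t = 0$ the curves are the lines through points of $F$, and over $t = 1$ they are the images of these under $\Phi$. So both boundary components of $\curve$ are copies of $\tP$. We will construct a normal map
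\[
e: \curve \longrightarrow \tP \times [0,1].
\]

\emph{The map.} The component $u_2$ lies in the space $\Omega^2_1\CP{n}$ of degree one maps $(S^2,\infty) \to (\CP{n},o)$, which is homotopy equivalent to $\Omega^2S^{2n+1}$. The holomorphic maps form a subspace homotopy equivalent to $S^{2n-1}$, and this sphere generates $\pi_{2n-1}(\Omega^2_1\CP{n})$ \cite{segal}. The next homology of $\Omega^2S^{2n+1}$ is in degree $4n-2$, so the inclusion is $(4n-3)$-connected. It is also equivariant under reparametrization.

Since $\dim \moduli = 4n-7$, the family of maps $u_2$ can be deformed, relative to $\infty$, to a family $\bar u_2$ of holomorphically parametrized lines through $o$. We call such a deformation a \emph{straightening}. We require it to be constant for $t = 0$, and to be given by the linear homotopy for $t = 1$. The map $\bar u_2$ has a tautological lift to $\tCP$, and we set
\[
e(t,u,z) = (u_1(z),\bar u_2(z),t).
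\]
This is the identity for $t = 0$. For $t = 1$ the linear homotopy connects it to $\widetilde\Phi$. We insert that homotopy in a collar, so that $e$ becomes a diffeomorphism on the boundary.

\emph{The bundle isomorphism.} For a complex vector bundle $V \to \curve$, let $\ind(V)$ be the index bundle over $\moduli$ of a fibrewise real Cauchy--Riemann operator, acting on sections which vanish at $\infty$. These operators form an affine space. Hence $\ind(V)$ is independent of the operator, additive, and invariant under deformations of $V$, in each case through a stable isomorphism which is canonical up to homotopy. Let $\mathfrak{a}$ be the bundle of holomorphic vector fields on the fibres of $\curve$ which vanish at $\infty$. By regularity,
\[
T\moduli \oplus \mathfrak{a} \cong \R \oplus T_{u(\infty)}F \oplus \ind(u_1^*T\CP{m}) \oplus \ind(u_2^*T\CP{n}).
\]
A complex-linear Cauchy--Riemann operator on a line bundle of degree zero is invertible on the sections which vanish at $\infty$. So \eqref{eq:euler} identifies the first index bundle with zero. The straightening identifies the second one with $\ind(\bar u_2^*T\CP{n})$. This is the sum of $\mathfrak{a}$ and the tangent bundle of the space of lines through $o$. Adding the vertical tangent bundle of $\curve$, we obtain a stable isomorphism
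\[
T\curve \cong \R \oplus T_{u_1(\infty)}\CP{m} \oplus \bar u_2^*T\tCP.
\]
The bundle $u_1^*L$ has degree zero on each curve. It is therefore isomorphic to the bundle with constant fibre $L_{u_1(\infty)}$, and the isomorphisms which are the identity at $\infty$ form a contractible space. By \eqref{eq:euler}, this identifies $T_{u_1(\infty)}\CP{m}$ stably with $u_1^*T\CP{m}$. Thus $e$ is a normal map, and we define
\[
\nu(\Phi) = \nu(e) \in [\Sigma\tP_+,G/O].
\]

With one more parameter the moduli space has dimension $4n-6$. A straightening given on its boundary then still extends, and the same recipe produces a normal cobordism. Hence $\nu(\Phi)$ is independent of all choices, and depends only on the class of $\Phi$ in $\pi_0(\Gamma)$. An isotopy in the whole of $\Aut(P,\eta)$ need respect neither $F$ nor the linear homotopy. The next result deals with such isotopies.

\begin{prop} \label{th:vanishing}
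Suppose that $\Phi$ has finite order in $\pi_0(\Gamma)$ and is isotopic to the identity in $\Aut(P,\eta)$. Then $\nu(\Phi^d) = 0$ for some $d > 0$ which is prime to $p$.
\end{prop}

\section{Proof of Proposition \ref{th:vanishing} \label{sec:vanishing}}

Let $\Phi_t$ be a symplectic isotopy from $\id$ to $\Phi$. The path $\pr_2\Phi_t$, closed up by the linear homotopy, defines an element
\[
\gamma \in \Pi = \pi_1(\mathrm{Map}(P,\CP{n}),\pr_2).
\]
Our first aim is to make $\gamma$ trivial.

The Postnikov tower of $\CP{n}$ filters $\Pi$ by subquotients of $H^i(P;\pi_{i+1}(\CP{n}))$. These groups vanish unless $i = 2n+2j$ with $0 \leq j \leq m$. Let $h$ be the hyperplane class of $\CP{n}$. The term $j = 0$ gives a homomorphism
\[
a: \Pi \longrightarrow H^{2n}(P;\Z)/(n+1)h^n.
\]
The other terms have the stable stems of dimensions $2,4,\dots,2m$ as coefficients. These have no $p$-torsion, because the first even stem with $p$-torsion is the one of dimension $2n$ \cite{toda}. So $\ker a$ is finite, of order prime to $p$.

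Suppose that an element of $\Pi$ comes from a loop of diffeomorphisms, and let $E \to S^2$ be the bundle clutched by that loop. Let $\tilde h \in H^2(E)$ be an extension of $h$, and $\tau$ the generator of $H^2(S^2)$. The first $k$-invariant of $\CP{n}$ is $h^{n+1}$, so the value of $a$ is determined by $\tilde h^{n+1} = \pm\tau a$. In particular a generator of $\pi_1(PU(n+1))$ has $a = \pm h^n$. For a loop in $\Aut(P,\eta)$, Seidel's splitting theorem \cite[Proposition 6.2]{seidel} says that $H^*(E;\Q)$ is the tensor product over $\Q[\tau]/\tau^2$ of deformations of $H^*(\CP{m})$ and $H^*(\CP{n})$. For such a loop, therefore, $a$ is a multiple of $h^n$.

Precomposition with $\Phi$ and the linear homotopy define an automorphism $\Phi^*$ of $\Pi$. It acts trivially on the quotients of the filtration, because $\Phi$ acts trivially on cohomology. Concatenating the paths $\Phi_t\Phi^i$ gives an isotopy from $\id$ to $\Phi^d$, whose class is
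\[
\gamma_d = \gamma \cdot \Phi^*\gamma \cdots (\Phi^*)^{d-1}\gamma.
\]
Thus $a(\gamma_d) = d\,a(\gamma)$. If $\Phi^d$ is trivial in $\pi_0(\Gamma)$, then by convexity $\gamma_d$ comes from a loop in $\Aut(P,\eta)$. As $H^{2n}(P;\Z)/\Z h^n$ is torsion-free, it follows that $a(\gamma)$ is a multiple of $h^n$. After composing $\Phi_t$ with a loop in $PU(n+1)$, we may assume that $\gamma \in \ker a$.

The automorphism $\Phi^*$ of $\ker a$ has order prime to $p$, since it is trivial on the quotients of a normal series. Hence the semidirect product of $\ker a$ and the group generated by this automorphism has order prime to $p$. If $d$ is that order, then $\gamma_d = 1$. Replace $\Phi$ by $\Phi^d$, so that $\gamma = 1$.

The same Postnikov argument shows that $\pi_1(\mathrm{Map}(\CP{m},\CP{m}),\id) \cong \Z/(m+1)$ is generated by a loop in $PU(m+1)$. Composing $\Phi_t$ with such loops does not affect $\gamma$. So we can also assume that the loop $\pr_1\Phi_t|F$ is contractible.

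It follows that $\Phi_t$ is homotopic, relative to its endpoints, to a path of smooth maps $G_t: P \to P$ such that $\pr_2G_t$ is the linear homotopy and $G_t$ is the identity near $F$. Consider the map $G(q,t) = (G_t(q),t)$ from $P \times [0,1]$ to itself. It is homotopic to a diffeomorphism relative to the boundary, so $\nu(G) = 0$. It is also the identity over a neighbourhood of $F \times [0,1]$, and so lifts to a map $\widetilde G$ of $\tP \times [0,1]$. By (N2), $\nu(\widetilde G)$ is the pullback of $\nu(G)$ under the blowdown map. Hence $\nu(\widetilde G) = 0$, and it remains to prove that $\nu(\Phi) = \nu(\widetilde G)$.

Let $G_{s,t}$ be the homotopy, with $G_{0,t} = \Phi_t$ and $G_{1,t} = G_t$. Choose a generic family $J_{s,t}$ of tame almost complex structures with
\[
J_{0,t} = (\Phi_t)_*J_0, \quad J_{1,t} = J_t, \quad J_{s,0} = J_0, \quad J_{s,1} = \Phi_*J_0.
\]
Consider the space of quadruples $(s,t,q,u)$, where $q \in F$ and $u$ is a $J_{s,t}$-holomorphic sphere of class $A$ with $u(\infty) = G_{s,t}(q)$. It is a compact manifold with corners, of dimension $4n-6$. Over $s = 1$ it is $\moduli$. Over $s = 0$ it consists of the images under $\Phi_t$ of the lines through $q$, so the universal curve there is $\tP \times [0,1]$.

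By homotopy lifting, there are maps $R_{s,t}: F \to U(n+1)$ such that $R_{s,t}(q)$ takes $\pr_2G_{s,t}(q)$ to $o$, and which are the identity if $s = 1$ or $t \in \{0,1\}$. Repeat the construction of section \ref{sec:invariant} with $R_{s,t}(q)u_2$ in place of $u_2$. In the bundle isomorphism, identify $T_qF$ with $T_{u_1(\infty)}\CP{m}$ by parallel transport along the path $\pr_1G_{s',t}(q)$, $s \leq s' \leq 1$.

Over $s = 0$ we prescribe the straightening as follows. On a line through $q$, use the maps $R_{s',t}(q)\pr_2G_{s',t}$ for $0 \leq s' \leq 1$, and then the linear homotopy from $\pr_2G_t$ to $\pr_2$. This agrees with the earlier requirements at $t = 0,1$, and it ends at the line itself. We obtain a normal cobordism from $e$ to the map
\[
\tP \times [0,1] \longrightarrow \tP \times [0,1]
\]
whose $\CP{m}$-component is $\pr_1\Phi_t$ and whose other components are the projections, modified as before in a collar of $t = 1$. The maps $\pr_1G_{s,t}$ and the linear homotopy deform this to $\widetilde G$, relative to the boundary. By (N1), $\nu(\Phi) = \nu(\widetilde G) = 0$. \qed

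\section{The main computation \label{sec:computation}}

Let $c$ be the Pontryagin--Thom map of the Hopf sphere $\iota(S) \times \{0\}$, framed by the coordinates $(x,\log|y|,z)$.

\begin{prop} \label{th:computation}
For every $f \in \pi_3(\Diff_c(\R^k))$ one has $\nu(\Phi_f) = (\pm 2\theta_f) \circ \Sigma c$.
\end{prop}

We begin with two observations about holomorphic sections. Let $W$ be $N$, $\C^k$, or an open subset of one of them. Let $\Omega$ be a closed two-form on $W \times S^2$ which restricts to the symplectic form on each fibre. The $\Omega$-orthogonal complement of the fibres is a connection $\nabla$. Choose compatible almost complex structures on the fibres. A map $v$ to $W$, defined on $S^2$ or on a disc in it, will be called a \emph{solution} if $\nabla v$ is complex linear. Solutions satisfy the energy identity \cite[Chapter 8]{mcduff-salamon}
\begin{equation} \label{eq:energy}
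\frac12\int|\nabla v|^2 = \int_{\mathrm{graph}(v)}\Omega \; - \int \Omega^{\mathrm{hor}}(v),
\end{equation}
where $\Omega^{\mathrm{hor}}$ is the restriction of $\Omega$ to the horizontal planes.

We will use the forms $\Omega_t$ of \eqref{eq:forms}, extended over $N \times S^2$ by the product form of $N$. On $\C^k \times S^2$ we will also use
\[
\Omega_{t,\sigma} = (1-\sigma)\Omega_t + \sigma(\Psi_t)_*\omega, \qquad (t,\sigma) \in Q = [0,1]^2.
\]
Since $\Psi_t$ preserves $K \times S^2$, each $\Omega_{t,\sigma}$ has a primitive which vanishes on that submanifold. Our solutions will be null-homologous spheres, or discs in $\C^k$ with boundary on $K$. For all of them the first term on the right of \eqref{eq:energy} is zero.

Fix tubular neighbourhoods $U_2 \Subset U_1 \Subset U_0$ of $S$, independent of $\varepsilon$, such that the maps $\psi_{1,z}$ are supported in $U_2$ for all small $\varepsilon$. Outside $U_2$, the fibrewise almost complex structures will be independent of $z$ and taken from a compact family which is independent of $\varepsilon$.

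\begin{enumerate}
\item[(S1)] \emph{If $t = 0$, $t = 1$ or $\sigma = 1$, the solutions are the horizontal sections, and they are regular.} In these cases the form is the image of the product form under a fibrewise symplectic map, so $\Omega^{\mathrm{hor}} = 0$ and the energy vanishes. The same identity for the linearized equation shows that its kernel consists of horizontal sections. Its dimension is then equal to the index.
\item[(S2)] \emph{For the forms $\Omega_t$ and small $\varepsilon$, every nonconstant solution lies in a fixed compact subset of $U_1$.} Because of the scaling \eqref{eq:scaling}, the energy is $O(\varepsilon^2)$. Outside $U_2$ a solution is an ordinary pseudo-holomorphic curve. By the monotonicity lemma \cite{sikorav}, one which meets $U_2$ does not have enough energy to go a definite distance away from $U_2$. One which misses $U_2$ has energy zero.
\end{enumerate}

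Where it is needed, we achieve regularity by adding a small generic inhomogeneous term to the equation. We leave the cases in (S1) unperturbed. For the forms $\Omega_t$ we take the term to be supported in $U_2 \times D$. This is enough, since a solution whose graph misses that set is constant and regular. It does not affect (S2).

\proof[Proof of Proposition \ref{th:computation}]
{\bf Step 1.} \emph{Localization near the Hopf sphere.} The definition of $\nu$ applies equally to the diffeomorphism $\Psi$, if $J_t$ is tamed by $\eta_t$ and ends at $\Psi_*J_0$. The diffeomorphisms $\chi_s^{-1}\Psi$ and the paths of forms $\chi_{st}^*\eta_t$ deform these data into $\Phi_f$ and the constant path. All the forms are cohomologous, so the cobordism argument of section \ref{sec:invariant} shows that we may compute $\nu(\Phi_f)$ in this way.

Take $J_t = J_0$ outside $U_2 \times D$. Inside, choose $J_t$ so that it preserves the fibres and the horizontal planes of $\Omega_t$, is compatible on the fibres, and makes the coordinate $z$ holomorphic. Such a structure is compatible with $\eta_t$, and $J_0$ and $\Psi_*J_0$ are of this kind. A small inhomogeneous term amounts to a tame perturbation of $J_t$ for which $z$ is still holomorphic.

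A curve in $\moduli$ which is contained in $\CP{m} \times H$ is an ordinary line. Any other curve meets that divisor only at $u(\infty) \in F$, and does so transversally. Along it, $z$ has a single simple pole and $z'$ is bounded. So it is the graph of a null-homologous solution $v: S^2 \to N$ for $\Omega_t$. Conversely, each such graph is a curve in $\moduli$. We straighten by deforming the $\C^{n-1}$-component of $v$ linearly to its value at $\infty$. Reversing this deformation inside $N \times S^2 \subset \tP$ shows that $e$ is homotopic, relative to the boundary, to the evaluation map
\begin{equation} \label{eq:evaluation}
(t,v,z) \longmapsto (v(z),z,t),
\end{equation}
extended by the identity on the lines in $\CP{m} \times H$.

By (S2), this map is a diffeomorphism over the complement of a compact subset of $U_1 \times S^2 \times [0,1]$. Modulo reparametrizations, the linearized problem for $u$ with its constraint at $\infty$ is the linearized problem for $v$ on $v^*TN$. Since $L$ is trivial on $U_1$, the bundle isomorphism of section \ref{sec:invariant} takes the following form for solutions in $U_1$. One trivializes $v^*TN$ by the Euler trivialization, deforms the linearized operator to the standard $\bar\partial$, and identifies the constant sections with $T_{v(z)}N$. By Lemma \ref{th:embedding} we may use the coordinates of $\C^k$ in place of the Euler trivialization. On constant solutions, every trivialization gives the same result.

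Finally, deform the fibrewise almost complex structures on $U_1$ to the standard structure of $\C^k$. By (S1) and (S2) this yields a compactly supported normal cobordism. Put $Y = S^2 \times (0,1)$, and let a superscript $+$ denote one-point compactification. We have shown that $\nu(\Phi_f)$ is the extension by zero of a class
\[
\nu_0 \in [(U_1 \times Y)^+,G/O] \cong [(U \times Y)^+,G/O],
\]
namely the normal invariant of \eqref{eq:evaluation} for the forms $\Omega_t$ and the standard complex structure.

{\bf Step 2.} \emph{Reduction to $K$.} For $\lambda = (t,\sigma) \in Q$, the equation for solutions in $\C^k$, with its generic perturbation, reads
\begin{equation} \label{eq:cr}
\bar\partial v = X_\lambda(z,v),
\end{equation}
where $X_\lambda$ is a smooth $\C^k$-valued $(0,1)$-form with compact support in the variable $v$. Every solution stays within a bounded distance of a constant. So evaluation is a proper normal map to $\C^k \times S^2 \times Q$, with the bundle isomorphism described in Step 1. It is a diffeomorphism outside a compact set and, by (S1), over three sides of $Q$. Over the fourth side $\sigma = 0$ it is the map of Step 1, extended by the identity.

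Let $e_K: \curve_K \to K \times S^2 \times Q$ be the transverse preimage of $K$. Thus $\curve_K$ consists of the triples $(\lambda,v,\zeta)$, where $v$ solves \eqref{eq:cr} on $S^2$ and $v(\zeta) \in K$. This map is a diffeomorphism over all of $\partial Q$.

The normal invariant over $\C^k \times S^2 \times Q$ is a null-homotopy of the composite $(\C^k \times Y)^+ \to (U \times Y)^+ \to G/O$. By (N3) its restriction to $K$ is $\nu(e_K)$. The cofibre sequence
\[
(K \times Y)^+ \longrightarrow (\C^k \times Y)^+ \longrightarrow (U \times Y)^+ \stackrel{\delta}{\longrightarrow} \Sigma(K \times Y)^+
\]
therefore shows that $\nu_0 = (\pm\nu(e_K)) \circ \delta$. The map $\delta$ is given by the coordinates $(x,\log|y|)$. So it remains to prove that $\nu(e_K)$ is $\pm2\theta_f$, composed with the collapse onto the top cell $S^{2n}$.

{\bf Step 3.} \emph{A cobordism of discs.} We open up the point $\zeta$ into a hole, and let the hole grow until it has covered the sphere. Write $\zeta^*$ for the antipode of $\zeta$. For $0 \leq \rho < \pi$ let $\Delta \subset S^2$ be the set of points at spherical distance at least $\rho$ from $\zeta$. If $\rho > 0$, let $r: S^2 \to S^2$ be the identity outside $\Delta$, and the anticonformal reflection in $\partial\Delta$ on $\Delta$. If $\rho = 0$, let $r$ be the constant map to $\zeta$. For a continuous $\C^k$-valued $(0,1)$-form $\alpha$, let $b$ be the function of mean value zero with $\bar\partial b = 1_\Delta\alpha$, and set
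\[
T_{\zeta,\rho}\,\alpha = b + \overline{b \circ r}, \qquad T_{\zeta,\pi} = 0.
\]
The inverse of $\bar\partial$ is bounded from $L^4$ to the H\"older space $C^{1/2}$. Hence the $T_{\zeta,\rho}$ are compact operators with values in $C^0(S^2,\C^k)$, and they depend continuously in norm on $(\zeta,\rho) \in S^2 \times [0,\pi]$. Consider the equation
\begin{equation} \label{eq:fixed}
v = x + T_{\zeta,\rho}X_\lambda(\cdot,v), \qquad x \in K,\quad v \in C^0(S^2,\C^k).
\end{equation}
For $\rho = 0$ its solutions form $\curve_K$. For $\rho = \pi$ they are the constants in $K$. For $0 < \rho < \pi$, the function $\overline{b \circ r}$ is holomorphic on $\Delta$ and equal to $\bar b$ on $\partial\Delta$. So restriction to $\Delta$ identifies the solutions of \eqref{eq:fixed} with the solutions of \eqref{eq:cr} on $\Delta$ which have boundary on $K$. The solution space is proper over the parameters $(x,\zeta,\lambda,\rho)$, and for large $|x|$ it consists only of the constant $v = x$.

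Suppose that $\lambda \in \partial Q$. By (S1) and (S2), the solutions for $\rho < \pi$ are then horizontal sections with values in $K$, and they are regular. On the side $\sigma = 1$ they are given on $\Delta$ by $v(z) = f_{t,z}(x_0)$ with $x_0 \in K$. On the other sides they are constant. For all $\rho$, including $\rho = \pi$, the map $v \mapsto v(\zeta^*)$ is therefore a diffeomorphism from the set of solutions to $K$. For $\rho = 0$ one has $v(\zeta) = g_{\lambda,\zeta}(v(\zeta^*))$, where
\[
g_{\lambda,\zeta} = \begin{cases} f_{t,\zeta} \circ f_{t,\zeta^*}^{-1} & \text{if } \lambda = (t,1),\\ \id & \text{on the other sides of } Q. \end{cases}
\]

To obtain a smooth solution space, replace $T$ by a smooth family of compact operators which is close to it in norm and still vanishes for $\rho = \pi$. For $\rho = 0$, do this by replacing $b(\zeta)$ with a smooth average of $b$ near $\zeta$. The solutions of \eqref{eq:cr} on $S^2$ are smooth, so this changes $\curve_K$ only by a small isotopy. Over $\partial Q$, regularity shows that the solution sets and the maps $g_{\lambda,\zeta}$ also change only by small isotopies. We suppress these changes from the notation.

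After a further small perturbation of finite rank away from the boundary, the solutions of \eqref{eq:fixed} form a cobordism $\mathcal{W}$ from $\curve_K$ to $K \times S^2 \times Q$. Deforming the compact part of the linearized equation to zero gives a stable isomorphism between $T\mathcal{W}$ and the tangent bundle of the parameter space. For $\rho = 0$ this is the deformation of the linearized operator to $\bar\partial$, so it restricts to the bundle isomorphism of $e_K$.

Define a map $\mathcal{W} \to K \times S^2 \times Q \times [0,\pi]$ as follows. Its last three components are $(\zeta,\lambda,\rho)$. Its first component is $v(\zeta)$ for $\rho = 0$, is $g_{\lambda,\zeta}(v(\zeta^*))$ for $\lambda \in \partial Q$, and is $x$ for large $|x|$. These prescriptions are consistent, and they extend over $\mathcal{W}$ because $K$ is a vector space. The result is a normal cobordism as in (N1). Its end $\rho = \pi$ is a compactly supported map from $K \times S^2 \times Q$ to itself, covering the identity of $S^2 \times Q$, whose restriction to the boundary is the diffeomorphism $g$. By convexity, any two such extensions of $g$ are homotopic.

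The family $f_{t,z}$ is trivial unless $z$ lies in a small disc. So $g$ is the product of two diffeomorphisms with supports in disjoint balls. The first is $f$, regarded as a diffeomorphism of $\R^{k+3}$. The second is its inverse, conjugated by the antipodal map of $S^2$, which reverses orientation. Inversion and reversal of orientation both act on $\Theta_{2n}$ by $-1$. Hence the two diffeomorphisms define the same homotopy sphere. By (N4), $\nu(e_K)$ is $\pm2\theta_f$ on the top cell. \qed

\section{Conclusion}

To deduce Theorem \ref{th:main}, take $f$ as in Lemma \ref{th:gromoll}. By Proposition \ref{th:smooth}, $\Phi_f$ is smoothly isotopic to the identity, and its order in $\pi_0(\Gamma)$ is a power of $p$. For any $d > 0$ prime to $p$, Proposition \ref{th:computation} and Lemma \ref{th:hopf} give
\[
\nu(\Phi_f^d) = \nu(\Phi_{df}) = (\pm 2d\,\theta_f) \circ \Sigma c \neq 0.
\]
By Proposition \ref{th:vanishing}, the class of $\Phi_f$ in $\pi_0(\Aut(P,\eta))$ is nontrivial. A suitable power of it has order exactly $p$, and lies in the kernel of $\beta_0$. \qed

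The splitting theorem which we used in section \ref{sec:vanishing} led Seidel to the following conjecture \cite[Section 7]{seidel}. Let $(M,\omega)$ and $(M',\omega')$ be closed symplectic manifolds. Let $E \to S^d$ be a smooth bundle with fibre $M \times M'$, whose cohomology surjects onto that of the fibre. Suppose that $E$ has a fibrewise symplectic structure modelled on $\lambda\omega + \omega'$ for every large $\lambda$. The conjecture is that $H^*(E)$ is then \emph{semi-split} with respect to $H^*(M)$. This means that the inclusion $H^*(M) \to H^*(M \times M')$ lifts to a map of $H^*(S^d)$-algebras from a flat deformation of $H^*(M)$ to $H^*(E)$. The usual suspension of a Hamiltonian loop shows that some hypothesis on $M'$ is needed.

\begin{prop}
This conjecture is false for $M = \CP{1}$, $M' = T^2$ and $d = 3$.
\end{prop}

\proof Write $\omega' = da \wedge db$. Let $g_a$ be a smooth loop in $SU(2)$, and let $h_a$ be the Hamiltonians of mean value zero which generate its action on $\CP{1}$. Choose their sign so that the pullback of $\omega$ under $(q,a) \mapsto g_a(q)$ is $\omega + da \wedge d(h_a \circ g_a)$. Then
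\[
(q,a,b) \longmapsto \big(g_a(q),\,a,\,b - \lambda h_a(g_a(q))\big)
\]
preserves $\lambda\omega+\omega'$ for every $\lambda > 0$. Apply this to an $S^2$-family of loops which generates $\pi_3(SU(2))$, and clutch a bundle $E \to S^3$. Letting $\lambda$ tend to zero, one sees that the smooth bundle is independent of $\lambda$. Its total space is the projectivization of an $SU(2)$-bundle over $T^2 \times S^3$ with $c_2 = \pm[da] \times \tau$, where $\tau$ generates $H^3(S^3)$. In particular its cohomology surjects onto that of the fibre.

The generator of $H^2(\CP{1})$ has a unique lift $\tilde u \in H^2(E)$, and $\tilde u^2 = -c_2 \neq 0$. But a flat deformation of $H^*(\CP{1})$ over $H^*(S^3)$ vanishes in degree four. \qed

The numerical hypotheses of Theorem \ref{th:main} come from using the first nonzero group of the cokernel of $J$ at each odd prime. We do not know for which other pairs $(m,n)$ the map $\beta_0$ has a kernel. The argument also says nothing about the connectedness of $\Aut(\CP{n})$. It needs a homotopically nontrivial isotropic sphere, and a single projective space has none.

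\begin{thebibliography}{99}

\bibitem{abouzaid} M.~Abouzaid, \emph{Framed bordism and Lagrangian embeddings of exotic spheres}, Ann. of Math. \textbf{175} (2012).

\bibitem{abk} P.~Antonelli, D.~Burghelea and P.~Kahn, \emph{The non-finite homotopy type of some diffeomorphism groups}, Topology \textbf{11} (1972).

\bibitem{budney} R.~Budney, \emph{A family of embedding spaces}, Geom. Topol. Monogr. \textbf{13} (2008).

\bibitem{cks} R.~Casals, A.~Keating and I.~Smith, \emph{Symplectomorphisms of exotic discs}, J. \'Ec. polytech. Math. \textbf{5} (2018).

\bibitem{css} D.~Crowley, T.~Schick and W.~Steimle, \emph{The derivative map for diffeomorphism of disks: an example}, arXiv:2012.13634.

\bibitem{dre} G.~Dimitroglou Rizell and J.~D. Evans, \emph{Exotic spheres and the topology of symplectomorphism groups}, J. Topol. \textbf{8} (2015); arXiv:1407.3173.

\bibitem{ekholm-smith} T.~Ekholm and I.~Smith, \emph{Exact Lagrangian immersions with a single double point}, J. Amer. Math. Soc. \textbf{29} (2016).

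\bibitem{em} Y.~Eliashberg and N.~Mishachev, \emph{Introduction to the $h$-principle}, Amer. Math. Soc., 2002.

\bibitem{farrell-hsiang} F.~T. Farrell and W.~C. Hsiang, \emph{On the rational homotopy groups of the diffeomorphism groups of discs, spheres and aspherical manifolds}, Proc. Sympos. Pure Math. \textbf{32}, Part 1 (1978).

\bibitem{frank} D.~Frank, \emph{An invariant for almost-closed manifolds}, Bull. Amer. Math. Soc. \textbf{74} (1968).

\bibitem{gromov85} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985).

\bibitem{igusa} K.~Igusa, \emph{The stability theorem for smooth pseudoisotopies}, $K$-Theory \textbf{2} (1988).

\bibitem{kedra-mcduff} J.~Kedra and D.~McDuff, \emph{Homotopy properties of Hamiltonian group actions}, Geom. Topol. \textbf{9} (2005).

\bibitem{madsen-milgram} I.~Madsen and R.~J. Milgram, \emph{The classifying spaces for surgery and cobordism of manifolds}, Princeton Univ. Press, 1979.

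\bibitem{mcduff-salamon} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem{rognes} J.~Rognes, \emph{Two-primary algebraic $K$-theory of pointed spaces}, Topology \textbf{41} (2002); \emph{The smooth Whitehead spectrum of a point at odd regular primes}, Geom. Topol. \textbf{7} (2003).

\bibitem{savelyev-shelukhin} Y.~Savelyev and E.~Shelukhin, \emph{$K$-theoretic invariants of Hamiltonian fibrations}, arXiv:1508.06793.

\bibitem{segal} G.~Segal, \emph{The topology of spaces of rational functions}, Acta Math. \textbf{143} (1979).

\bibitem{seidel} P.~Seidel, \emph{On the group of symplectic automorphisms of $\CP{m} \times \CP{n}$}, arXiv preprint, March 1998.

\bibitem{seidel-lectures} P.~Seidel, \emph{Lectures on four-dimensional Dehn twists}, Lecture Notes in Math. \textbf{1938}, Springer, 2008.

\bibitem{sikorav} J.-C. Sikorav, \emph{Some properties of holomorphic curves in almost complex manifolds}, in: Holomorphic curves in symplectic geometry, Birkh\"auser, 1994.

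\bibitem{toda} H.~Toda, \emph{$p$-primary components of homotopy groups IV: Compositions and toric constructions}, Mem. Coll. Sci. Univ. Kyoto Ser. A \textbf{32} (1959).

\bibitem{wall} C.~T.~C. Wall, \emph{Surgery on compact manifolds}, 2nd ed., Amer. Math. Soc., 1999.

\end{thebibliography}

\end{document}
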